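\documentclass[10pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\PW}{\mathrm{PW}}
\newcommand{\fs}{\mathfrak s}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

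\title{\sc Nonlinear stability of the Abrikosov vortex lattice\\ under localised perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the hexagonal vortex lattice filling the plane is nonlinearly stable, for all time and modulo slowly varying deformations, under the lowest Landau level equation and under the weakly coupled rotating Gross--Pitaevskii equation. For the time-dependent Ginzburg--Landau equations of any type-II superconductor near the upper critical field, we show that it is asymptotically stable. No symmetry is required of the perturbation. The proofs rest on a Korn-type inequality in the quasimomentum representation, modelled on the one for the bending of a thin rod.
\end{abstract}

\section{Introduction}

This paper concerns the long-time behaviour of an infinite hexagonal lattice of quantised vortices after a small square-integrable disturbance. We first consider two Hamiltonian models of a rapidly rotating condensate, the lowest Landau level equation and the Gross--Pitaevskii equation, in which the magnetic potential is prescribed. For these we prove that the solution remains for all time a slightly strained copy of the lattice (Theorem \ref{thm:ham}). We then let the magnetic potential evolve, as it does in a superconductor, and prove that the solution returns to the lattice (Theorem \ref{thm:gl}).

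Vortex lattices were predicted by Abrikosov \cite{Abr}, and the hexagonal one was singled out in \cite{KRA}. Their existence near the upper critical field $H_{c_2}$ is proved in \cite{Odeh,TS}, and the reduction to the lowest Landau level is studied in \cite{ABN,AS}. The variational theory has recently advanced quickly: see \cite{Leble,OAI} for point configurations and \cite{DS,Ratio} for the Abrikosov ratio in the lowest Landau level. To our knowledge these works do not treat the evolution problem. We use none of their results, and we make no claim about global minimality.

Less is known about the dynamics. For the lowest Landau level equation, whose general theory is developed in \cite{GGT}, the closest work is that of Germain, Schwinte and Thomann \cite{GST}. They prove \emph{linear} stability of the hexagonal lattice under perturbations that share one of its periods, so that the problem is posed on a strip. Nonlinear stability on the strip is left open there, and so are both linear and nonlinear stability in the plane, see \cite[Section 1.6]{GST}. Theorem \ref{thm:ham} and Remarks \ref{rem:linear}, \ref{rem:strip} answer these questions.

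For the time-dependent Ginzburg--Landau equations the closest work is that of Sigal and Tzaneteas. Periodic perturbations are treated in \cite{ST1}. In \cite{ST2} they prove asymptotic stability under $H^1$ perturbations that satisfy a parity condition, provided that two functions of the lattice are positive; for the hexagonal lattice the signs of these functions were determined numerically. Theorem \ref{thm:gl} needs neither the parity condition nor a sign hypothesis.

The difficulty in all three models is that the lattice is very soft. In the lowest Landau level, the bottom Bloch eigenvalue of the Hessian vanishes to \emph{fourth} order in the quasimomentum $\chi$, as has long been known in physics \cite{Eil,SHM}. The same degeneracy occurs in the bending of a thin elastic rod. Cherednichenko, Vel\v{c}i\'c and \v{Z}ubrini\'c \cite{CVZ} handle it by a Korn-type inequality on each fibre of the Gelfand transform: they subtract a $\chi$-dependent Bernoulli--Navier ansatz and estimate each amplitude with its own power of $|\chi|$. We carry this idea over to the vortex lattice. The phase of the condensate takes the place of the deflection of the rod, the displacement of the vortices that of the slope, and the strain of the lattice that of the curvature.

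Section \ref{sec:setting} contains the models, the results and an account of the method. The spectral estimate and the Korn-type inequality are proved in Section \ref{sec:apriori}, and are turned into a nonlinear energy bound in Section \ref{sec:energy}. The two theorems are proved in Sections \ref{sec:ham} and \ref{sec:gl}. Classical material is collected in the Appendix.

We finish with notation. Points and vector fields in $\R^2$ are identified with complex numbers, $x^\perp=(-x_2,x_1)$, $x\wedge y=x^\perp\cdot y$, and $\partial,\bar\partial$ are the Wirtinger derivatives. We write $\nabla^\perp f=(\nabla f)^\perp$, $\curl^*=-\nabla^\perp$, $\nabla_A=\nabla-iA$ and $\Delta_A=\nabla_A\cdot\nabla_A$. The norm of $L^2(\R^2)$ is $\|\cdot\|$, the Fourier transform $f\mapsto\widehat f$ is unitary, and $\langle f\rangle$ is the mean of a periodic function. Outside Section \ref{sec:gl}, the positive constants $c,C$ do not depend on the small parameter $\eps$.

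\section{Setting and main results}\label{sec:setting}

\subsection{The vortex lattice}

Put $A_0(x)=x^\perp$ and
\[
D_A=\tfrac12\bigl((\nabla_A)_1+i(\nabla_A)_2\bigr),\qquad \partial_A=\tfrac12\bigl((\nabla_A)_1-i(\nabla_A)_2\bigr).
\]
For $A=A_0$ we write $\nabla_0$ and $D$. Then $\partial_{A_0}=-D^*$, $DD^*=D^*D+1$ and $-\Delta_{A_0}=4D^*D+2$. Let $\cH^1=\{w\in L^2:\nabla_0w\in L^2\}$. By the diamagnetic inequality, the Sobolev and Ladyzhenskaya inequalities hold in $\cH^1$. The \emph{lowest Landau level} is $\cF=\{w\in L^2:Dw=0\}$, and on it the $\cH^1$ and $L^\infty$ norms are bounded by the $L^2$ norm. The orthogonal projection $\Pi$ onto $\cF$ has an integral kernel with Gaussian decay, so it also acts on $L^\infty$. The magnetic translations $(R_\xi f)(x)=e^{ix\wedge\xi}f(x+\xi)$ commute with $\nabla_0$.

Let
\[
\Lambda=\sqrt\ell\,\bigl(\Z+e^{i\pi/3}\Z\bigr),\qquad \ell=2\pi/\sqrt3,
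\]
be the hexagonal lattice with cell area $\pi$, and let $\sigma_\Lambda$ be its Weierstrass function. Denote by $\varphi$ the positive multiple of $e^{-|z|^2/2}\sigma_\Lambda(z)$ with $\langle|\varphi|^2\rangle=1$. Its zeros are simple and form the set $\Lambda$. Moreover $D\varphi=0$, and $R_\lambda\varphi=\varsigma_\lambda\varphi$ for $\lambda\in\Lambda$, with signs $\varsigma_\lambda=\varsigma_{-\lambda}$. We call $f$ \emph{equivariant} if $R_\lambda f=\varsigma_\lambda f$ for all $\lambda\in\Lambda$. Every equivariant solution of $Df=0$ is a multiple of $\varphi$, because $f/\varphi$ is an elliptic function with at most one pole per cell. Set
\[
\beta=\langle|\varphi|^4\rangle,\qquad u_0=\beta^{-1/2}\varphi .
\]

We study the lowest Landau level equation, the rotating Gross--Pitaevskii equation with coupling strength $\eps$, and the time-dependent Ginzburg--Landau equations:
\begin{gather}
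i\partial_tu=\Pi(|u|^2u)-u,\qquad Du=0;\label{LLL}\\
i\partial_tu=\eps^{-1}D^*Du+(|u|^2-1)u;\label{GP}\\
\begin{aligned}
\tau_1(\partial_t+iV)\psi&=\Delta_A\psi+\mu\psi-\kappa^2|\psi|^2\psi,\\
\tau_2(\partial_tA+\nabla V)&=-\curl^*\curl A+\Im(\bar\psi\nabla_A\psi).
\end{aligned}\label{GL}
\end{gather}
The term $-u$ in \eqref{LLL}, \eqref{GP} can be removed by a time-dependent phase. In \eqref{GL}, $\tau_1,\tau_2>0$, $\kappa>1/\sqrt2$, and $V$ is the electric potential. Lengths are scaled so that the mean magnetic field is $2$, and then $\mu/2$ is the ratio of $H_{c_2}$ to the mean field. For \eqref{GL} we introduce $\nu,\eps,u$ by
\[
\nu=(\kappa^2-\tfrac12)^{-1},\qquad \mu=2+4\eps+2\nu\eps/\beta,\qquad \psi=2\sqrt{\nu\eps}\,u .
\]
Thus small $\eps>0$ corresponds to mean fields just below $H_{c_2}$. To \eqref{GP} we assign $\nu=0$, and to \eqref{LLL} we assign $\nu=\eps=0$; in both cases $A=A_0$.

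All three models have the energy density
\begin{equation}\label{density}
\mathsf e(u,A)=\frac{|D_Au|^2}{\eps}+\frac{N(u,A)^2}{\eta}+\frac12(|u|^2-1)^2,
\end{equation}
where $N(u,A)=\curl A-2+2\nu\eps(|u|^2-\beta^{-1})$ and $\eta=16\nu\eps^2$. Here and below, a fraction with zero denominator is omitted; its numerator then vanishes identically. For \eqref{GL}, Bogomolny's identity $|\nabla_A\psi|^2=4|D_A\psi|^2+|\psi|^2\curl A+\curl\Im(\bar\psi\nabla_A\psi)$ shows that $\eta\mathsf e$ differs by a constant and a curl from the usual density
\[
|\nabla_A\psi|^2+(\curl A)^2-\mu|\psi|^2+\tfrac12\kappa^2|\psi|^4 .
\]

The stationary lattices are provided by the following classical result \cite{Odeh,TS}. The form in which we need it is derived in Section \ref{app:exist}.

\begin{proposition}\label{prop:exist}
For each model, with $\eps$ small, there are smooth fields $Z_\eps=(u_\eps,A_\eps)$, $A_\eps=A_0+\alpha_\eps$, and $p_\eps,q_\eps$ with the following properties. The functions $u_\eps,p_\eps$ are equivariant, $\alpha_\eps,q_\eps$ are real and periodic, and $\alpha_\eps=0$ if $\nu=0$. One has $D_{A_\eps}u_\eps=\eps p_\eps$ and $N(Z_\eps)=\eta q_\eps$. In $C^2$ of a period cell,
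\[
u_\eps=u_0+O(\eps),\qquad \alpha_\eps=O(\eps),\qquad p_\eps=p_0+O(\eps),\qquad q_\eps=O(1),
\]
where $p_0$ does not depend on $\nu$. For all Schwartz $v$ and $a=a_1+ia_2$,
\begin{equation}\label{EL}
\Re\int_{\R^2}\Bigl[(|u_\eps|^2-1)\bar u_\eps v+\bar p_\eps\bigl(D_{A_\eps}v-\tfrac i2au_\eps\bigr)+q_\eps\bigl(\curl a+4\nu\eps\,\bar u_\eps v\bigr)\Bigr]=0 .
\end{equation}
\end{proposition}

A \emph{configuration} is a pair $Z=Z_\eps+Y$, where $Y=(w,b)$ belongs to $\cF\times\{0\}$ for \eqref{LLL}, to $\cH^1\times\{0\}$ for \eqref{GP}, and to $\cH^1\times H^1(\R^2;\R^2)$ for \eqref{GL}. We write $\|Y\|_1=\|w\|_{\cH^1}+\|b\|_{H^1}$. For Schwartz $Y$ the relative energy is
\[
E(Z)=\int_{\R^2}\bigl(\mathsf e(Z)-\mathsf e(Z_\eps)\bigr)=E_2(Y)+E_3(Y)+E_4(Y),
\]
with $E_k$ homogeneous of degree $k$. The linear term vanishes by \eqref{EL}, which is to say that $Z_\eps$ is stationary. The right-hand side extends $E$ continuously to all configurations.

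\subsection{Deformations of the lattice}

Let $P$ be the Fourier projection onto the unit disc, and let $\PW$ denote the real functions, or vector fields, in its range in $L^2$. By Bernstein's inequality, all derivatives of $U\in\PW$ of order at least one are bounded in $L^2\cap L^\infty$ by multiples of $\|\nabla U\|$.

For a displacement $U$ with $\|\nabla U\|_{L^\infty}<1/2$ and a real function $\theta$, put $\Phi(x)=x+U(x)$ and
\[
T_{U,\theta}(u,A)=\Bigl(e^{i(\theta-x\wedge U)}\,u\circ\Phi,\ \ (\nabla\Phi)^\top A\circ\Phi+\nabla(\theta-x\wedge U)\Bigr).
\]
This is the pull-back by $\Phi$ followed by a change of gauge. A \emph{representation} of a configuration $Z$ is a triple $X=(U,v,a)$ such that
\[
T_{U,\theta}Z=(u_\eps+v,\,A_\eps+a),\qquad U\in\PW,
\]
for some $\theta\in H^2$. We set
\[
\tn X=\|\nabla U\|+\|v\|_{\cH^1}+\|a\|_{H^1},\qquad d(Z)=\inf\bigl\{\tn X: X\text{ represents }Z\bigr\}.
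\]
So $d$ measures the total strain and the residual error, but not the displacement itself. Clearly $d(Z_\eps+Y)\le\|Y\|_1$.

Write $T_Uf=e^{-ix\wedge U}f\circ\Phi$ and $\omega_U=2U^\perp+(U\wedge\partial_1U,\,U\wedge\partial_2U)$. Direct differentiation gives
\begin{equation}\label{transport}
\begin{gathered}
T_{U,0}(u,A_0+\alpha)=\bigl(T_Uu,\ A_0+(\nabla\Phi)^\top\alpha\circ\Phi+\omega_U\bigr),\\
\nabla_0T_Uf=(\nabla\Phi)^\top T_U\nabla_0f+i\omega_UT_Uf,\qquad \frac{d}{dt}T_{tU}f=U\cdot T_{tU}\nabla_0f .
\end{gathered}
\end{equation}
It follows that $(v,a)\in\cH^1\times H^1$ depends continuously on $(Z,U,\theta)$, and that it is Schwartz when $Z-Z_\eps$, $U$ and $\theta$ are.

\subsection{Main results}

\begin{theorem}[Stability under the Hamiltonian flows]\label{thm:ham}
There are $\eps_0,\delta,C>0$ with the following property. Consider either \eqref{LLL} with $w_0\in\cF$ and $m_0=\|w_0\|$, or \eqref{GP} with $0<\eps\le\eps_0$, $w_0\in\cH^1$ and $m_0=\|w_0\|+\eps^{-1/2}\|Dw_0\|$. If $m_0\le\delta$, then the solution with $u(0)=u_\eps+w_0$ is global and
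\begin{equation}\label{main}
\sup_{t\in\R}\,d\bigl(u(t),A_0\bigr)\le Cm_0 .
\end{equation}
In particular, the following holds at every time $t$.

{\rm(a)} On every disc $B_\rho(y)$ the solution is close to a translate of the lattice:
\[
\inf_{\xi\in\R^2,\ \vartheta_0\in\R}\ \bigl\|u(t)-e^{i\vartheta_0}R_\xi u_\eps\bigr\|_{L^2(B_\rho(y))}\le C_\rho m_0,
\]
where $C_\rho$ depends only on $\rho$.

{\rm(b)} For \eqref{LLL}, the zeros of $u(t)$ are simple and can be labelled $(z_\lambda)_{\lambda\in\Lambda}$ so that
\[
\sum_{|\lambda-\lambda'|^2=\ell}\bigl|(z_\lambda-z_{\lambda'})-(\lambda-\lambda')\bigr|^2\le Cm_0^2 .
\]
\end{theorem}

\begin{remark}
The deformations are needed: for \eqref{LLL}, the bound $\sup_t\|u(t)-u_0\|\le C\|w_0\|$ is false, see Remark \ref{rem:linear}. Theorem \ref{thm:ham} asserts stability in the sense of Lyapunov, and we do not prove dispersive decay.
\end{remark}

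\begin{theorem}[Asymptotic stability under the Ginzburg--Landau flow]\label{thm:gl}
For every $\kappa>1/\sqrt2$ there is $\eps_0>0$ with the following property. Let $0<\eps\le\eps_0$, $\tau_1,\tau_2>0$ and $\psi_\eps=2\sqrt{\nu\eps}\,u_\eps$. Consider \eqref{GL} in the gauge
\[
V=\tau_1\Im(\bar\psi_\eps\psi)-\tau_2\dv(A-A_\eps),
\]
and put $Y=(\psi-\psi_\eps,A-A_\eps)$. There are $\delta,C>0$, depending on $\kappa,\eps,\tau_1,\tau_2$, such that for $\|Y(0)\|_1\le\delta$ the solution exists for all $t\ge0$ and
\[
\sup_{t\ge0}\|Y(t)\|_1\le C\|Y(0)\|_1,\qquad \lim_{t\to\infty}\|Y(t)\|_1=0 .
\]
\end{theorem}

\subsection{Method of proof and relation to earlier work}

Both theorems come from the inequality $E(Z)\ge c\,d(Z)^2$, valid for small $d(Z)$. The argument has three stages.
\begin{itemize}
\item In the lowest Landau level the Hessian has two Bloch eigenvalues, of orders $1$ and $|\chi|^4$. The lower one is the function $\gamma_k$ of \cite{ST2}, where its theta series is also given; we prove its positivity by hand. Then, following \cite[Section 3]{CVZ}, we subtract from the soft mode its first-order Taylor polynomial in $\chi$. In physical space this is the ansatz $i\theta u_0+\frac12\nabla^\perp\theta\cdot\nabla_0u_0$.
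\item The ansatz is the linearisation of an exact deformation $T_{U,\theta}$. In deformed coordinates the energy depends on $U$ only through $\nabla U$, which the Korn-type inequality controls. Absorbing a neutral mode into a change of the spatial variable is a device from the theory of wave trains \cite{DSSS,JZ}. The three models are treated together by regarding the first two terms of \eqref{density} as penalties, as in the augmented Lagrangian method.
\item Theorem \ref{thm:ham} follows by the energy method for orbital stability, cf.\ \cite{Wein}. For Theorem \ref{thm:gl}, the positivity of $E$ bounds its cubic part by its quadratic and quartic parts. This is why no parity condition is needed.
\end{itemize}

\subsection{Gelfand transform}

The dual lattice is $2\Lambda^\perp$, and its nonzero vectors have length at least $2\sqrt\ell>3$. Consequently, for a bounded periodic $F$ and $g,g'\in\PW$,
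\begin{equation}\label{mean}
P(Fg)=\langle F\rangle g,\qquad \int Fgg'=\langle F\rangle\int gg' ,
\end{equation}
and $\int Fg=\langle F\rangle\int g$ if $g$ is also Schwartz. Let $\cB$ be the Voronoi cell of $2\Lambda^\perp$. The magnetic Gelfand transform
\[
(\mathfrak Gw)(\chi,\cdot)=\frac12\sum_{\lambda\in\Lambda}\varsigma_\lambda R_\lambda\bigl(e^{-i\chi\cdot x}w\bigr),\qquad\chi\in\cB,
\]
takes values in equivariant functions, turns $\nabla_0$ into $\nabla_0+i\chi$, and satisfies
\[
w=\frac1{2\pi}\int_\cB e^{i\chi\cdot x}\,\mathfrak Gw\,d\chi,\qquad \|w\|^2=\int_\cB\langle|\mathfrak Gw|^2\rangle\,d\chi .
\]
If $g\in\PW$ and $F$ is equivariant, then $\mathfrak G(gF)=\widehat g(\chi)F$. The Fourier transform of $\bar\varphi w$ at $\chi\in\cB$ is $\langle\bar\varphi\,\mathfrak Gw\rangle$.

Throughout we put $h=\chi^\perp/2$, so that $h$ ranges over the Voronoi cell of $\Lambda$. The function $\varphi_\chi=T_h\varphi$ is equivariant, and $e^{i\chi\cdot x}\varphi_\chi=R_h\varphi$ is annihilated by $D$. Applying $R_{-h}$, one sees that $\varphi_\chi$ spans the kernel of the fibre of $D$. Hence
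\[
w\in\cF\quad\Longleftrightarrow\quad \mathfrak Gw=f(\chi)\varphi_\chi\ \text{ with } f\in L^2(\cB).
\]

\section{Auxiliary results and a priori estimates}\label{sec:apriori}

For \eqref{LLL} the quadratic part of the energy is
\begin{align*}
\mathfrak h(w)&=\int_{\R^2}\Bigl[(2|u_0|^2-1)|w|^2+\Re(\bar u_0^2w^2)\Bigr]\\
&=\frac1\beta\int_\cB\Bigl[(2I-\beta)|f(\chi)|^2+\Re\bigl(Jf(\chi)f(-\chi)\bigr)\Bigr]d\chi,
\end{align*}
where $I(\chi)=\langle|\varphi|^2|\varphi_\chi|^2\rangle$ and $J(\chi)=\langle\bar\varphi^2\varphi_\chi\varphi_{-\chi}\rangle$ are even. Write $f=f_1+if_2$ with $f_k(-\chi)=\overline{f_k(\chi)}$. Then
\begin{equation}\label{fibre}
\mathfrak h(w)=\frac1\beta\int_\cB\mathbb M\binom{f_1}{f_2}\cdot\overline{\binom{f_1}{f_2}}\,d\chi,\qquad
\mathbb M=\begin{bmatrix}2I-\beta+\Re J&-\Im J\\-\Im J&2I-\beta-\Re J\end{bmatrix}.
\end{equation}
The eigenvalues of $\mathbb M$ are $\gamma_\pm=2I-\beta\pm|J|$.

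\subsection{Spectral estimates}

Since $T_h=\exp(\bar hD-hD^*)$, $[D,D^*]=1$ and $D\varphi=0$, the coherent state formula gives $\langle\bar\varphi T_h\varphi\rangle=e^{-|h|^2/2}$ for every $h\in\C$. For equivariant $F$ one has $e^{-2ix\wedge\lambda}F=\varsigma_\lambda T_\lambda F$, and also $T_\lambda T_h=e^{-i\lambda\wedge h}T_{\lambda+h}$. We thus obtain the Fourier series
\[
\bar\varphi\varphi_\chi=\sum_{\lambda\in\Lambda}\varsigma_\lambda\,e^{-i\lambda\wedge h-|\lambda+h|^2/2}\,e^{2ix\wedge\lambda}.
\]
With $r=|h|^2$, Parseval's identity yields
\begin{equation}\label{series}
I=e^{-r}\sum_{\lambda}e^{-|\lambda|^2}\cosh(2\lambda\cdot h)=\sum_\lambda e^{-|\lambda|^2}\cos(2\lambda\wedge h),\qquad J=e^{-r}\sum_\lambda e^{-|\lambda|^2-2\bar\lambda h}.
\end{equation}
The first expression for $I$ comes from $I=\langle|\bar\varphi\varphi_\chi|^2\rangle$, and the second from $|\varphi_\chi|=|\varphi(\cdot+h)|$.

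\begin{lemma}\label{lem:theta}
For all $\chi\in\cB$ one has $\gamma_-(\chi)\ge\frac1{100}e^{-r}r^2$, where $r=|\chi|^2/4$. Furthermore,
\begin{equation}\label{twoorders}
\mathfrak h(w)\ge c\int_\cB\bigl(|f_1|^2+|\chi|^4|f_2|^2\bigr)d\chi\qquad\forall w\in\cF .
\end{equation}
\end{lemma}

\begin{proof}
On $\cB$ we have $r\le\ell/3<1.21$. Put $M_n=\sum|\lambda|^{2n}e^{-|\lambda|^2}$ and $M_*=\sum\lambda^6e^{-|\lambda|^2}\in\R$. Then $M_0=\beta$. Comparing the terms of order $r$ in the two expressions for $I$ gives $M_1-\beta=-M_1$, so $M_1=\beta/2$.

The shells $|\lambda|^2=\ell,3\ell,4\ell$ contain six points each, and on them $\lambda^6/|\lambda|^6=1,-1,1$, respectively. The other nonzero points have $|\lambda|^2=n\ell$ with $n\ge7$. There are at most $6n$ of them for each $n$, so they contribute less than $10^{-4}$ to $M_0$ and to $M_*$. We have $\ell=3.62759\ldots$ and $e^{-\ell}=0.026579\ldots$. To three decimals, the first three shells contribute $2.099,\,0.013,\,0.001$ to $M_2$ and $7.613,\,0.145,\,0.009$ to $M_3$. In this way
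\[
1.159<\beta<1.16,\qquad M_2>2.1,\qquad M_3>7.7,\qquad M_4>27,\qquad 0<M_*<7.5 .
\]

We bound $\cosh$ from below by its Taylor polynomial of degree eight, and average over rotations of $\lambda$ by multiples of $\pi/3$. For $k=2,4,6,8$ the averages of $(2\lambda\cdot h)^k$ are
\[
2|\lambda|^2r,\qquad 6|\lambda|^4r^2,\qquad 20|\lambda|^6r^3+2\Re(\bar\lambda^6h^6),\qquad 70|\lambda|^8r^4+16|\lambda|^2r\Re(\bar\lambda^6h^6),
\]
and the last is at least $54|\lambda|^8r^4$. Set $\zeta=\frac4{45}M_*h^6$, so that $|\zeta|\le\frac23r^3$. For $r\le1.21$ we get
\begin{align*}
2e^rI&\ge2\beta+\beta r+1.05\,r^2+0.427\,r^3+\tfrac1{16}\Re\zeta+0.072\,r^4,\\
\beta e^r&\le\beta+\beta r+0.58\,r^2+0.194\,r^3+0.063\,r^4 .
\end{align*}

By symmetry, the power series of $e^rJ$ contains only the powers $h^{6k}$, and it begins with $\beta+\zeta$. We have $t^ne^{-3t/4}\le(n/2)^n$ for $t\ge0$, and Poisson summation gives $\sum_{\lambda\ne0}e^{-|\lambda|^2/4}=4\sum_\lambda e^{-4|\lambda|^2}-1<3.1$. Hence $M_n\le3.1(n/2)^n$ for $n\ge1$, and
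\begin{equation}\label{Jtail}
|e^rJ-\beta-\zeta|\le\sum_{k\ge2}\frac{(4r)^{3k}M_{3k}}{(6k)!}\le3.1\sum_{k\ge2}\frac{(6kr)^{3k}}{(6k)!}\le0.02\,r^6 .
\end{equation}
Altogether,
\[
e^r\gamma_-\ge0.47\,r^2+0.23\,r^3-0.02\,r^6+\tfrac1{16}\Re\zeta-\bigl(|\beta+\zeta|-\beta\bigr).
\]

If $\Re\zeta\ge0$, then $h$ makes an angle of at most $\pi/12$ with a shortest vector of $\Lambda$. Since $h$ lies in the Voronoi cell, $r\le\ell/(4\cos^2\frac\pi{12})<1$. Therefore
\[
e^r\gamma_-\ge r^2(0.47-0.437\,r-0.02\,r^4)\ge0.01\,r^2 .
\]
If $\Re\zeta<0$, then $|\beta+\zeta|-\beta\le|\zeta|^2/(2\beta)\le0.51|\zeta|$. Therefore
\[
e^r\gamma_-\ge r^2(0.47-0.152\,r-0.02\,r^4)\ge0.2\,r^2 .
\]
This proves the first claim.

Near $\chi=0$ we have $\mathbb M_{11}\ge\beta$ and $\mathbb M_{22}\ge\gamma_-\ge c|\chi|^4$, while $\mathbb M_{12}=O(|\chi|^6)$ by \eqref{Jtail}. Away from $\chi=0$ the matrix $\mathbb M$ is uniformly positive. This gives \eqref{twoorders}.
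\end{proof}

\begin{remark}\label{rem:linear}
The linearisation of \eqref{LLL} at $u_0$ reads
\[
\beta\,\partial_t\binom{f_1}{f_2}=\begin{bmatrix}0&1\\-1&0\end{bmatrix}\mathbb M\binom{f_1}{f_2}.
\]
By Lemma \ref{lem:theta}, its frequencies $\pm\beta^{-1}\sqrt{\gamma_+\gamma_-}$ are real. It conserves $\mathfrak h$, so the right-hand side of \eqref{twoorders} stays bounded. This is linear stability in the plane. At $\chi=0$ the system is $\partial_tf_1=0$, $\partial_tf_2=-2f_1$, so by continuity in $\chi$ the linear propagator has norm at least $2|t|$ on $\cF$. As the propagator is the derivative of the nonlinear flow at $u_0$, no bound $\sup_t\|u(t)-u_0\|\le C\|w_0\|$ can hold for all small $w_0$.
\end{remark}

\subsection{Korn-type inequality}

The next statement is the counterpart of the Korn-type inequality for rods in \cite[Section 3.1]{CVZ}.

\begin{proposition}\label{prop:korn}
Let $w\in\cF$ and $\theta\in\PW$. Put $U=\frac12\nabla^\perp\theta$ and $v=w+i\theta u_0+U\cdot\nabla_0u_0$. Then
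\[
c\bigl(\|\nabla U\|^2+\|v\|_{\cH^1}^2\bigr)\le\mathfrak h(w)+\|P\Im(\bar u_0v)\|^2 .
\]
\end{proposition}

\begin{proof}
Let $g=\beta^{-1/2}\widehat\theta$. Since $\widehat U=ih\widehat\theta$,
\[
\mathfrak Gv=f\varphi_\chi+ig\,(\varphi+h\cdot\nabla_0\varphi)=\bigl(f_1+i(f_2+g)\bigr)\varphi_\chi-ig\,(\varphi_\chi-\varphi-h\cdot\nabla_0\varphi).
\]
By \eqref{transport}, the last bracket and its covariant gradient are $O(|\chi|^2)$. Hence
\[
\|\nabla U\|^2+\|v\|_{\cH^1}^2\le C\int_\cB\bigl(|f_1|^2+|f_2+g|^2+|\chi|^4|g|^2\bigr)d\chi .
\]
Next, $\langle\bar\varphi\varphi_\chi\rangle=e^{-|\chi|^2/8}$, and differentiating at $\chi=0$ gives $\langle\bar\varphi\nabla_0\varphi\rangle=0$. So on $\cB$ the Fourier transform of $\Im(\bar\varphi v)$ equals $G:=e^{-|\chi|^2/8}f_2+g$. For $|\chi|\le1$ this implies
\[
|f_2+g|+|\chi|^2|g|\le C\bigl(|G|+|\chi|^2|f_2|\bigr),
\]
while $g=0$ for $|\chi|>1$. The claim follows from \eqref{twoorders}.
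\end{proof}

\section{Analysis of the energy near deformed lattices}\label{sec:energy}

In this section $\nu\ge0$ is fixed and the three models are treated together. A configuration has many representations, and we favour those with a small \emph{defect}
\[
\fs(X)=\|P\Im(\bar u_0v)\|+\|Pa\|+\|\dv a\| .
\]

\subsection{Lower bound in a given representation}

\begin{proposition}\label{prop:lower}
There are $\eps_0,\delta_0>0$ such that, for $\eps\le\eps_0$, every representation $X$ of a configuration $Z$ with $\tn X\le\delta_0$ satisfies
\[
E(Z)\ge c\tn X^2-C\fs(X)^2 .
\]
\end{proposition}

The proof takes three steps.

\subsubsection*{1) Expansion in deformed coordinates}

Write $\tilde u=u_\eps+v$, $\tilde A=A_\eps+a$ and $j=\det\nabla\Phi=1+\dv U+\det\nabla U$. Put
\[
\mathcal D=(1+\partial U)D_{\tilde A}\tilde u-(\bar\partial U)\,\partial_{\tilde A}\tilde u,\qquad
\mathcal N=\curl\tilde A-2j+2\nu\eps j\bigl(|\tilde u|^2-\beta^{-1}\bigr).
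\]
By the chain rule, $\mathcal D=e^{i(\theta-x\wedge U)}j\,(D_Au)\circ\Phi$ and $\mathcal N=j\,N(Z)\circ\Phi$. In particular, $\mathcal D=0$ if $\eps=0$, and $\mathcal N=0$ if $\eta=0$. Completing squares, we obtain
\begin{equation}\label{squares}
j\,\mathsf e(Z)\circ\Phi=\frac{|\mathcal D-\eps jp_\eps|^2}{\eps j}+\frac{(\mathcal N-\eta jq_\eps)^2}{\eta j}+\mathcal L,
\end{equation}
where
\[
\mathcal L=\frac j2(|\tilde u|^2-1)^2+2\Re(\bar p_\eps\mathcal D)+2q_\eps\mathcal N-j\bigl(\eps|p_\eps|^2+\eta q_\eps^2\bigr).
\]

Suppose first that $Z-Z_\eps$, $U$ and $\theta$ are Schwartz. A change of variables on large discs shows that $j\,\mathsf e(Z_\eps)\circ\Phi-\mathsf e(Z_\eps)$ has integral zero. Thus $E(Z)=\int(j\,\mathsf e(Z)\circ\Phi-\mathsf e(Z_\eps))$. Now $\mathcal L$ is a polynomial in $\nabla U$, $v$, $a$, $\nabla_0v$, $\curl a$, with coefficients bounded uniformly in $\eps$, and it is affine in the last two variables. We examine it degree by degree.
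\begin{itemize}
\item The constant term is $\mathsf e(Z_\eps)$.
\item The term linear in $(v,a)$ has integral zero by \eqref{EL}. The term linear in $\nabla U$ has periodic coefficients, so its integral is zero because $U\in\PW$.
\item The quadratic term integrates to $Q(X)+O(\eps\tn X^2)$, where $Q$ is the bounded quadratic form obtained for $\eps=\nu=0$. Indeed, $u_\eps,\alpha_\eps,p_\eps$ are within $O(\eps)$ of $u_0,0,p_0$. The only quadratic term that contains $q_\eps$ without a factor $\eps$ is $-4q_\eps\det\nabla U$, and by \eqref{mean} its integral is $-4\langle q_\eps\rangle\int\det\nabla U=0$.
\item The other terms integrate to $O(\tn X^3)$ for $\tn X\le1$, by the Bernstein and Sobolev inequalities.
\end{itemize}
Similarly, $\mathcal D-\eps jp_\eps$ and $\mathcal N-\eta jq_\eps$ differ by $O(\eps\tn X+\tn X^2)$ in $L^2$ from, respectively,
\[
\cC_1X=Dv-\tfrac i2au_0+(\bar\partial U)D^*u_0,\qquad \cC_2X=\curl a-2\dv U .
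\]
Fix $K>0$. For small $\eps$, each fraction in \eqref{squares} is at least $2K$ times its numerator. This is also true of an omitted fraction, whose numerator vanishes. Hence
\begin{equation}\label{expansion}
E(Z)\ge Q(X)+K\bigl(\|\cC_1X\|^2+\|\cC_2X\|^2\bigr)-C_K\bigl(\eps+\tn X\bigr)\tn X^2 .
\end{equation}
For $\eps=\nu=0$ both fractions are absent, and
\begin{equation}\label{expansion0}
E(Z)=Q(X)+O(\tn X^3).
\end{equation}
By density and continuity, \eqref{expansion} and \eqref{expansion0} hold for all representations with $\tn X<1$.

\subsubsection*{2) The form $Q$ under the constraints}

Let $X=(U,v,0)$ with $U=\frac12\nabla^\perp\theta=i\bar\partial\theta$, $\theta\in\PW$, $v\in\cH^1$ and $\cC_1X=0$. Put
\[
w=v-i\theta u_0-U\cdot\nabla_0u_0=v-i\theta u_0+UD^*u_0 .
\]
Since $DD^*u_0=u_0$, we have $Dw=Dv-i(\bar\partial\theta)u_0+(\bar\partial U)D^*u_0+Uu_0=\cC_1X=0$. So $w\in\cF$.

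Consider the configuration $(u_0+tw,A_0)$ of the model \eqref{LLL}, and its representation with parameters $(tU,t\theta)$. By \eqref{transport} and the relation $2U^\perp+\nabla\theta=0$, this representation equals $tX+o(t)$ as $t\to0$. Dividing \eqref{expansion0} by $t^2$ gives $Q(X)=\mathfrak h(w)$. By Proposition \ref{prop:korn},
\begin{equation}\label{constrained}
c\tn X^2\le Q(X)+\fs(X)^2 .
\end{equation}

\subsubsection*{3) Removal of the constraints}

Let $X=(U,v,a)\in\PW\times\cH^1\times H^1$, with $\widehat U$ vanishing near the origin. Put $\varrho=\|\cC_1X\|+\|\cC_2X\|+\fs(X)$. Since $(1-P)\curl a=(1-P)\cC_2X$,
\[
\|a\|_{H^1}\le C\bigl(\|Pa\|+\|\dv a\|+\|(1-P)\curl a\|\bigr)\le C\varrho,
\]
and then also $\|\dv U\|\le C\varrho$. The divergence-free part $U'$ of $U$ has the form $\frac12\nabla^\perp\theta$ with $\theta\in\PW$, and $\|\nabla(U-U')\|=\|\dv U\|$.

The operator $S=D^*(DD^*)^{-1}:L^2\to\cH^1$ is a bounded right inverse of $D$. Set $v'=v-S\,\cC_1(U',v,0)$. Then $X'=(U',v',0)$ is as in Step 2, and $\tn{X-X'}\le C\varrho$. By \eqref{constrained},
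\[
c\tn{X'}^2\le Q(X)+C\varrho\tn X+C\varrho^2 .
\]
By Young's inequality, there are absolute constants $c,K$ such that
\[
c\tn X^2\le Q(X)+K\bigl(\|\cC_1X\|^2+\|\cC_2X\|^2+\fs(X)^2\bigr).
\]
The restriction on $\widehat U$ is removed by density. We use this $K$ in \eqref{expansion} and choose $\eps_0,\delta_0$ small. This proves Proposition \ref{prop:lower}.\qed

\subsection{Change of representation}

\begin{lemma}\label{lem:recentre}
If $X$ represents $Z$ and $m=\tn X$ is small enough, then $Z$ has a representation $X'$ with
\[
\tn{X'}\le Cm,\qquad \fs(X')\le C(\eps+m)m .
\]
\end{lemma}

\begin{proof}
We first remove the defect at the linear level. Define
\[
\theta_1=-\Delta^{-1}\dv(1-P)a,\qquad \theta_2=-\beta P\bigl(\Im(\bar u_0v)+|u_0|^2\theta_1\bigr),\qquad 2W^\perp=-Pa-\nabla\theta_2 .
\]
Then $\theta_2,W\in\PW$ and $\|\theta_1\|_{H^2}+\|\theta_2\|+\|W\|\le Cm$. Put
\[
v^\sharp=v+W\cdot\nabla_0u_0+i(\theta_1+\theta_2)u_0,\qquad a^\sharp=a+2W^\perp+\nabla(\theta_1+\theta_2).
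\]
Clearly $Pa^\sharp=0$. Also $P\Im(\bar u_0v^\sharp)=0$, by \eqref{mean} together with $\langle\bar u_0\nabla_0u_0\rangle=0$ and $\langle|u_0|^2\rangle=\beta^{-1}$.

Next, define $\Psi(x)=x+W'(x)$ by $\Phi\circ\Psi=x+U+W$, that is,
\[
W'+U\circ\Psi-U=W .
\]
This gives $|W'|\le2|W|$ and $|W'-W|\le Cm|W|$. Differentiating the relation twice, we find $|\nabla W'|+|\nabla^2W'|\le C(|W|+|\nabla W|+|\nabla^2W|)$. So $W'=O(m)$ in $H^2\cap W^{2,\infty}$. Write
\[
T_{W',0}(u_\eps+v,A_\eps+a)=(u_\eps+v_1,A_\eps+a_1).
\]
By \eqref{transport}, $\|(v_1,a_1)\|_1\le Cm$. The same formulae give $\|T_{W'}v-v\|+\|a\circ\Psi-a\|\le Cm^2$ and $T_{W'}u_\eps=u_\eps+W'\cdot\nabla_0u_\eps+O(|W'|^2)$. Hence
\[
\|v_1-v-W\cdot\nabla_0u_0\|+\|a_1-a-2W^\perp\|\le C(\eps+m)m .
\]

Let $\vartheta=\theta_2-\Delta^{-1}\dv(1-P)a_1$. Then $\|\vartheta\|_{H^2}\le Cm$ and $\|\vartheta-\theta_1-\theta_2\|_{H^1}\le C(\eps+m)m$. Set
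\[
X'=(U+W,v',a'),\qquad v'=e^{i\vartheta}(u_\eps+v_1)-u_\eps,\qquad a'=a_1+\nabla\vartheta .
\]
Composing the transformations, we see that $X'$ represents $Z$, with the gauge function $\vartheta+\theta\circ\Psi-W'\wedge(U\circ\Psi)\in H^2$. We have $\tn{X'}\le Cm$ and $(1-P)\dv a'=0$. Finally, $(v',a')$ differs from $(v^\sharp,a^\sharp)$ by at most $C(\eps+m)m$ in $L^2$. The bound on $\fs(X')$ follows.
\end{proof}

\subsection{Coercivity}

For the Ginzburg--Landau model we introduce the infinitesimal translations and gauge transformations
\[
\cT_k=\bigl((\nabla_{A_\eps})_ku_\eps,\ (\curl A_\eps)e_k^\perp\bigr),\quad k=1,2,\qquad \cG\theta=(i\theta u_\eps,\nabla\theta),
\]
where $e_1,e_2$ is the standard basis. We write $U\cdot\cT=U_1\cT_1+U_2\cT_2$.

\begin{proposition}\label{prop:coercive}
There are $\eps_0,\delta_1>0$ such that, for $\eps\le\eps_0$,
\begin{equation}\label{coercive}
E(Z)\ge c\,d(Z)^2\qquad\text{whenever}\quad d(Z)\le\delta_1 .
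\end{equation}
For the Ginzburg--Landau model, in addition, every $Y\in\cH^1\times H^1$ satisfies
\begin{equation}\label{lincoercive}
\inf_{U\in\PW,\ \theta\in H^2}\bigl(\|\nabla U\|+\|Y+U\cdot\cT+\cG\theta\|_1\bigr)^2\le CE_2(Y).
\end{equation}
\end{proposition}

\begin{proof}
Take a representation with norm $m$ close to $d(Z)$. Apply Lemma \ref{lem:recentre} to it, and then apply Proposition \ref{prop:lower} to $X'$. Since $\tn{X'}\ge d(Z)$,
\[
E(Z)\ge c\,d(Z)^2-C(\eps+m)^2m^2 .
\]
Letting $m\to d(Z)$ gives \eqref{coercive}, provided that $\eps_0$ and $\delta_1$ are small.

For \eqref{lincoercive}, let $X=(U,v,a)$ with $(v,a)=Y+U\cdot\cT+\cG\theta$. Note the identity
\[
(\nabla U)^\top\alpha_\eps+(U\cdot\nabla)\alpha_\eps=\nabla(U\cdot\alpha_\eps)+(\curl\alpha_\eps)U^\perp .
\]
With \eqref{transport}, it shows that the representation of $Z_\eps+tY$ with parameters $(tU,\,t\theta-tU\cdot\alpha_\eps)$ is $tX+o(t)$. So Proposition \ref{prop:lower} gives $E_2(Y)\ge c\tn X^2-C\fs(X)^2$ for every $(U,\theta)$.

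Given $(U,\theta)$, define $W$ and $\vartheta$ as in the proof of Lemma \ref{lem:recentre}, with $a_1$ replaced by $a+(\curl A_\eps)W^\perp$. The pair $(U+W,\theta+\vartheta)$ produces a triple $X'$ with $(1-P)\dv a'=0$ and $(v',a')=(v^\sharp,a^\sharp)+O(\eps\tn X)$ in $L^2$. Hence $\fs(X')\le C\eps\tn X$, and we conclude as before by letting $\tn X$ tend to its infimum.
\end{proof}

\section{Stability for a prescribed magnetic potential}\label{sec:ham}

\begin{proof}[Proof of Theorem \ref{thm:ham}, estimate \eqref{main}]
By Section \ref{app:cauchy}, the solution is global, $u-u_\eps\in C(\R;\cH^1)$, and $E$ is conserved. Formula \eqref{Efrozen} gives $E\le Cm_0^2$. Also $d(u(0),A_0)\le\|w_0\|_{\cH^1}\le Cm_0$.

Let $X$ represent $(u,A_0)$, with $\tn X\le2$. If we replace $u$ by $u+w$ and keep $U$ and $\theta$, then $v$ changes by $\tilde w=e^{i\theta}T_Uw$ and $a$ is unchanged. Since $a=\omega_U+\nabla\theta$, \eqref{transport} gives
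\[
(\nabla_0-ia)\tilde w=e^{i\theta}(\nabla\Phi)^\top T_U\nabla_0w .
\]
Therefore $\|\tilde w\|_{\cH^1}\le C(1+\|a\|_{L^4})\|w\|_{\cH^1}\le C\|w\|_{\cH^1}$, however large $U$ and $\theta$ are. It follows that $\min\{d,1\}$ is Lipschitz with respect to the $\cH^1$ norm, and hence continuous along the solution.

As long as $d(u(t),A_0)\le\delta_1$, inequality \eqref{coercive} gives $d(u(t),A_0)\le Cm_0$. For small $\delta$ the value $\min\{\delta_1,1/2\}$ is therefore never reached, and \eqref{main} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ham}, statements {\rm(a)} and {\rm(b)}]
Fix $t$ and a representation of $(u,A_0)$, $u=u(t)$, with $\tn X\le Cm_0$. Given $x_0$, put $B=B_{2\rho}(x_0)$, $\xi=U(x_0)$, $U_*=U-\xi$ and
\[
m(x_0)=\|\nabla U\|_{L^\infty(B)}+\|v\|_{L^2(B)}+\|a\|_{L^2(B)} .
\]
With $\theta_*=\theta-2x\wedge\xi-U_*\wedge\xi$, a direct computation gives
\[
u_\eps+v=e^{i\theta_*}T_{U_*}R_\xi u,\qquad \nabla\theta_*=a-\omega_{U_*} .
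\]
On $B$ we have $|U_*|+|\omega_{U_*}|+|T_{U_*}u_\eps-u_\eps|\le C_\rho m(x_0)$. By Poincar\'e's inequality, $\|\theta_*-\vartheta_0\|_{L^2(B)}\le C_\rho m(x_0)$ for some constant $\vartheta_0$. Hence $T_{U_*}(e^{i\vartheta_0}R_\xi u-u_\eps)$ is bounded by $C_\rho m(x_0)$ in $L^2(B)$. The image of $B$ under $x\mapsto x+U_*$ contains $B_\rho(x_0)$, so
\begin{equation}\label{local}
\|e^{i\vartheta_0}R_\xi u-u_\eps\|_{L^2(B_\rho(x_0))}\le C_\rho m(x_0).
\end{equation}
Taking $x_0=\Phi^{-1}(y)$ and applying $R_{-\xi}$ gives (a).

For (b), use \eqref{local} with $\rho=3$ and $x_0=\lambda\in\Lambda$. The function in \eqref{local} is annihilated by $D$, so by the mean value property it is bounded pointwise by $Cm(\lambda)$ on $B_2(\lambda)$. On the other hand, $|u_0(x)|\ge c|x-\lambda|$ for $|x-\lambda|\le3/2$. By Rouch\'e's theorem, $u$ has exactly one zero $z_\lambda$ in $B_{3/2}(\Phi(\lambda))$, counted with multiplicity, and $|z_\lambda-\Phi(\lambda)|\le Cm(\lambda)$. In particular, the $z_\lambda$ are distinct.

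These discs cover the plane, since the covering radius of $\Lambda$ is $\sqrt{\ell/3}<1.1$ and $\nabla U$ is uniformly small. So there are no other zeros. For neighbouring $\lambda,\lambda'$ we have $|U(\lambda)-U(\lambda')|\le Cm(\lambda)$. It remains to note that $\sum_\lambda m(\lambda)^2\le C\tn X^2$, by the Sobolev and Bernstein inequalities.
\end{proof}

\begin{remark}\label{rem:strip}
Estimate \eqref{main} also holds on the strip of \cite{GST}, that is, for perturbations with $R_\lambda w=\varsigma_\lambda w$ for $\lambda=\sqrt\ell$, all norms being taken on the cylinder $\R^2/\Z\lambda$. One takes $U$ and $\theta$ to be $\lambda$-periodic and restricts $\chi$ to the segment $\cB\cap\{\chi_1=0\}$. The proof is otherwise the same, because the estimates of Section \ref{sec:apriori} are pointwise in $\chi$, while \eqref{mean} and the Bernstein and Sobolev inequalities remain valid on the cylinder.
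\end{remark}

\section{The case of a self-consistent magnetic potential}\label{sec:gl}

We now fix $\nu>0$ and $\eps\in(0,\eps_0]$, and let constants depend on $\eps,\tau_1,\tau_2$. We use the variable $\psi$ in place of $u$. Thus $Y=(w,b)=(\psi-\psi_\eps,A-A_\eps)$, and $u_\eps$ is replaced by $\psi_\eps$ in $\cT_k$ and $\cG$. Write $\frac\eta2E=\cE(Y)=\cE_2+\cE_3+\cE_4$, and note that
\[
\cE_4(Y)=\int\Bigl(\frac12|b|^2|w|^2+\frac{\kappa^2}4|w|^4\Bigr).
\]
Let $(Y,Y')_0=\int(\tau_1\Re(\bar ww')+\tau_2\,b\cdot b')$, with norm $\|\cdot\|_0$. For this inner product the adjoint of $\cG$ is
\[
\cG^*Y=\tau_1\Im(\bar\psi_\eps w)-\tau_2\dv b,
\]
so the gauge of Theorem \ref{thm:gl} is $V=\cG^*Y$. The form
\[
[Y]^2=2\cE_2(Y)+\|\cG^*Y\|^2
\]
is non-negative by \eqref{lincoercive}. Its principal part is $\|\nabla_0w\|^2+\|\curl b\|^2+\tau_2^2\|\dv b\|^2$, so $[Y]+\|Y\|_0$ is equivalent to $\|Y\|_1$. Let $L\ge0$ be the associated self-adjoint operator. Then \eqref{GL} reads
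\begin{equation}\label{flow}
\partial_tY+LY=-\mathcal R(Y),\qquad \mathcal R(Y)=\operatorname{grad}(\cE_3+\cE_4)(Y)+\bigl(i(\cG^*Y)w,0\bigr).
\end{equation}

\subsection{Estimates of the nonlinear terms}

\begin{lemma}\label{lem:nonlin}
For all $Y\in\cH^1\times H^1$,
\[
\|Y\|_{L^4}^2\le C\|Y\|_1[Y],\qquad 0\le\cE_4(Y)\le C\|Y\|_1^2[Y]^2,\qquad |\cE_3(Y)|\le C\|Y\|_1[Y]^2 .
\]
In particular, $L$ is injective.
\end{lemma}

\begin{proof}
The operator $\cG^*\cG=-\tau_2\Delta+\tau_1|\psi_\eps|^2$ is an isomorphism $H^2\to L^2$, both on the plane and on periodic functions. So there are smooth periodic $\zeta_1,\zeta_2$ such that $\widetilde\cT_k=\cT_k+\cG\zeta_k$ satisfies $\cG^*\widetilde\cT_k=0$.

Take $U\in\PW$ and $\theta\in H^2$, and let $m=\|\nabla U\|+\|Y+U\cdot\cT+\cG\theta\|_1+\|\cG^*Y\|$. With $\tilde\theta=\theta-\sum_kU_k\zeta_k$,
\[
U\cdot\cT+\cG\theta=U\cdot\widetilde\cT+\cG\tilde\theta+\Bigl(0,\sum_k\zeta_k\nabla U_k\Bigr),
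\]
and so $\|Y+U\cdot\widetilde\cT+\cG\tilde\theta\|_1\le Cm$. We apply $\cG^*$ to this expression. Since $\cG^*\widetilde\cT_k=0$, we have $\|\cG^*(U\cdot\widetilde\cT)\|\le C\|\nabla U\|$. Hence $\|\tilde\theta\|_{H^2}\le Cm$, and
\[
\|Y+U\cdot\widetilde\cT\|_1\le Cm .
\]

The fields $\widetilde\cT_1,\widetilde\cT_2$ are linearly independent over $\R$. Indeed, multiplying their first components by $\bar\psi_\eps$ and taking real parts gives $\frac12\partial_k|\psi_\eps|^2$. These two functions are independent for small $\eps$, because $\partial_1|u_0|^2$ and $\partial_2|u_0|^2$ are. By \eqref{mean}, it follows that $\|U\|\le C\|U\cdot\widetilde\cT\|\le C(m+\|Y\|_1)$. Ladyzhenskaya's inequality now gives
\[
\|Y\|_{L^4}^2\le C\bigl(m^2+\|U\|\,\|\nabla U\|\bigr)\le Cm\bigl(m+\|Y\|_1\bigr).
\]
By \eqref{lincoercive}, the infimum of $m$ is at most $C[Y]\le C\|Y\|_1$. This proves the first estimate, and the second follows from it.

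By \eqref{coercive}, there is $\delta_2>0$ such that $\cE\ge0$ on the ball $\|Y\|_1\le\delta_2$. For $Y\ne0$, we use $\cE(\pm sY)\ge0$ with $s=\delta_2/\|Y\|_1$. This gives $|\cE_3(Y)|\le s^{-1}\cE_2(Y)+s\,\cE_4(Y)$, which implies the third estimate.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gl}}

\subsubsection*{1) Global existence and stability}

The map $\mathcal R$ is a sum of quadratic terms with at most one derivative and cubic terms with none. It is therefore locally Lipschitz from $\cH^1\times H^1$ to $L^{4/3}$, and $\|\mathcal R(Y)\|_{L^{4/3}}\le C\|Y\|_1^2$ for $\|Y\|_1\le1$. For $0<t\le1$, the spectral theorem, Ladyzhenskaya's inequality and duality give
\[
\|e^{-tL}F\|_1\le Ct^{-1/2}\|F\|_0,\qquad \|e^{-tL}F\|_1\le Ct^{-3/4}\|F\|_{L^{4/3}} .
\]
By contraction, \eqref{flow} has a unique local solution that is continuous in $\cH^1\times H^1$, and it can be continued as long as $\|Y\|_1$ stays bounded. It is $C^1$ with values in the dual space, which justifies the identities below.

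While $\|Y\|_1$ is small, Lemma \ref{lem:nonlin} gives
\[
\frac12\frac d{dt}\|Y\|_0^2=-[Y]^2-3\cE_3(Y)-4\cE_4(Y)\le-\frac12[Y]^2 .
\]
Hence
\begin{equation}\label{L2}
\|Y(t)\|_0^2+\int_0^t[Y]^2\le\|Y(0)\|_0^2 .
\end{equation}
For $t\ge1$, Duhamel's formula yields
\begin{equation}\label{smoothing}
\|Y(t)\|_1\le C\|Y(t-1)\|_0+C\sup_{[t-1,t]}\|Y\|_1^2 ,
\end{equation}
and for $t\le1$ it yields $\|Y(t)\|_1\le C\|Y(0)\|_1+C\sup_{[0,t]}\|Y\|_1^2$. For small $\delta$, a continuity argument shows that the solution is global and that $\sup_t\|Y(t)\|_1\le C\|Y(0)\|_1$.

\subsubsection*{2) Convergence}

Let $s<T$, and put $Y'(t)=e^{-(T-t)L}Y(T)$ for $t\in[s,T]$. Then $\|Y'(t)\|_1\le C$, $\int_s^T[Y']^2\le C$, and
\begin{equation}\label{duality}
\|Y(T)\|_0^2=\bigl(e^{-(T-s)L}Y(s),Y(T)\bigr)_0-\int_s^T(\mathcal R(Y),Y')_0\,dt .
\end{equation}

Fix $\varrho\in(0,1)$. The function $r\mapsto(\cE_3+\cE_4)(Y+rY')$ is a polynomial of degree at most four. By Lemma \ref{lem:nonlin}, it is bounded by $C([Y]^2+\varrho^2[Y']^2)$ for $|r|\le\varrho$. Its derivative at $r=0$ is therefore at most $C(\varrho^{-1}[Y]^2+\varrho[Y']^2)$ in modulus. The remaining part of $(\mathcal R(Y),Y')_0$ is bounded by
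\[
C\|\cG^*Y\|\,\|Y\|_{L^4}\|Y'\|_{L^4}\le C[Y]^{3/2}[Y']^{1/2}\le C\bigl(\varrho^{-1}[Y]^2+\varrho[Y']^2\bigr).
\]
Since $L\ge0$ is injective, $e^{-tL}\to0$ strongly as $t\to\infty$. So \eqref{duality} implies
\[
\limsup_{T\to\infty}\|Y(T)\|_0^2\le C\Bigl(\varrho^{-1}\int_s^\infty[Y]^2+\varrho\Bigr).
\]
We let $s\to\infty$, using \eqref{L2}, and then $\varrho\to0$. This gives $\|Y(t)\|_0\to0$. By \eqref{smoothing}, the number $l=\limsup_{t\to\infty}\|Y(t)\|_1$ satisfies $l\le Cl^2$. As $l\le C\delta$, it follows that $l=0$.\qed

\section{Appendix}

\subsection{Proof of Proposition \ref{prop:exist}}\label{app:exist}

For $\eps>0$, the stationary equations of \eqref{GP} and \eqref{GL} are
\begin{gather*}
(-\Delta_A-2)u+4\eps(|u|^2-1)u+2\nu\eps(|u|^2-\beta^{-1})u=0,\\
\curl^*\curl A=4\nu\eps\Im(\bar u\nabla_Au).
\end{gather*}
The first equation implies that the current is divergence-free, so we may project the second onto divergence-free fields. We look for $u=t\varphi+\eps u'$ and $A=A_0+\eps\alpha'$ in $C^{3,1/2}$ of a cell. Here $t\in\R$, $u'$ is equivariant and orthogonal to $\varphi$, and $\alpha'$ is periodic and divergence-free. We require $u$ and $A$ to be odd, with $u(\bar z)=\overline{u(z)}$ and $A(\bar z)=-\overline{A(z)}$. The equations respect these symmetries.

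After division by $\eps$, the system is smooth in $(\eps,t,u',\alpha')$. We have $\Im(\bar\varphi\nabla_0\varphi)=-\frac12\curl^*|\varphi|^2$, so at $\eps=0$ the second equation becomes $\curl\alpha'=-2\nu t^2(|\varphi|^2-1)$. This determines $\alpha'$ in terms of $t$. Since $-\Delta_A-2=4D_A^*D_A+\eps\curl\alpha'$, the component of the first equation along $\varphi$ then becomes
\[
(4+2\nu/\beta)\,t\,(\beta t^2-1)=0,
\]
which has the simple root $t=\beta^{-1/2}$. The orthogonal component determines $u'$, because $D^*D$ is invertible on the complement of $\varphi$. The implicit function theorem gives a smooth branch $Z_\eps$, with $\alpha_\eps=0$ if $\nu=0$. The fields are smooth by elliptic regularity, and $p_\eps=\eps^{-1}D_{A_\eps}u_\eps$ is smooth in $\eps$ up to $\eps=0$.

Define the periodic vector field $F_\eps$ by $F_\eps\cdot a=\Re(-\frac i2\bar p_\eps au_\eps)$. If $\nu>0$, put $q_\eps=N(Z_\eps)/\eta$. Then \eqref{EL} is the Euler--Lagrange equation of \eqref{density}, and taking $v=0$ gives $\curl^*q_\eps=-F_\eps$. Moreover, $\langle q_\eps\rangle=(\langle|u_\eps|^2\rangle-\beta^{-1})/(8\eps)=O(1)$. Hence $q_\eps=O(1)$.

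If $\nu=0$, then \eqref{EL} holds for $a=0$. The first two terms of its integrand have zero real part for $(v,a)=(i\theta u_\eps,\nabla\theta)$, and so $\dv F_\eps=0$. As $F_\eps$ is odd, it has mean zero. Thus $F_\eps=-\curl^*q_\eps$ for a periodic $q_\eps$ with mean zero, and this gives \eqref{EL} for all $a$. The case $\eps=\nu=0$ is obtained in the limit.

Finally, for every $\nu$, letting $\eps\to0$ in \eqref{EL} with $a=0$ gives $D^*p_0=(1-|u_0|^2)u_0$. Since $D^*$ is injective on equivariant functions, $p_0$ does not depend on $\nu$.\qed

\subsection{The Cauchy problem for the Hamiltonian flows}\label{app:cauchy}

Let $\nu=0$, $w=u-u_\eps$ and $n=|u|^2-|u_\eps|^2$. Then
\begin{equation}\label{Efrozen}
E=\frac{\|Dw\|^2}\eps+\int(|u_\eps|^2-1)|w|^2+\frac12\|n\|^2,
\end{equation}
and \eqref{LLL}, \eqref{GP} are the Hamiltonian equations of $E$:
\[
i\partial_tw=\Pi\bigl((|u|^2-1)w+nu_0\bigr),\qquad i\partial_tw=\eps^{-1}D^*Dw+(|u|^2-1)w+nu_\eps .
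\]
The first is an ordinary differential equation in $\cF$ with a polynomial vector field, so it is locally well posed and conserves $E$.

In the second, the nonlinearity is a cubic polynomial in $w,\bar w$ whose coefficients have bounded covariant derivatives. The group $e^{-itD^*D}$ satisfies local Strichartz estimates by Mehler's formula, and it commutes with $D$ and $D^*$ up to phase factors. Local well-posedness in $\cH^1$, the blow-up alternative and the conservation of $E$ follow from the standard subcritical theory, see \cite[Chapters 3, 4 and Section 9.1]{Caz}.

In both cases, \eqref{Efrozen} gives $\|n\|^2\le2E+C\|w\|^2$, and hence
\[
\Bigl|\frac d{dt}\|w\|^2\Bigr|=2\Bigl|\int n\Im(\bar wu_\eps)\Bigr|\le C\bigl(|E|+\|w\|^2\bigr).
\]
So $\|w\|$ is bounded on bounded time intervals. By \eqref{Efrozen} the same is true of $\|w\|_{\cH^1}$, and the solution is global.

\end{document}
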